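\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\La}{\Lambda}
\newcommand{\Rh}{R_{\mathrm h}}
\newcommand{\gpe}{E^{\mathrm{GP}}}
\newcommand{\tfm}{\rho^{\mathrm{TF}}}
\newcommand{\At}{\mathcal{A}_{\mathrm{bulk}}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{teo}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\begin{document}

\title{From the Vortex Lattice to the Giant Vortex on a Disc:\\ Vortex Band, Crystalline Ring and a Sharp Zigzag Threshold}
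\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider ground states of the Gross-Pitaevskii energy in a rotating disc with Dirichlet boundary conditions and coupling $\eps^{-2}$, $\eps\to0$. The rotation speed $\Omega$ is comparable to, and smaller than, the giant vortex speed $\Omega_*=2/(3\pi\eps^2|\log\eps|)$. If $\Omega/\Omega_*<1$ is fixed, the vortices fill a band strictly inside the annular condensate, and we compute its edges and the vortex density. For $\Omega=\Omega_*(1-\tau|\log\eps|^{-1/2})$ we resolve individual vortices. If $\tau<3$, all but a vanishing fraction of them crystallize into a single equally spaced ring. If $\tau>3$, they do not lie on any single circle. This identifies a new critical speed with its sharp constant. The constant comes from a theorem on point charges: $N\ge3$ logarithmically repelling points in the potential $x^2+By^2$ have their ground state on the $x$-axis if and only if $B\ge N-1$.
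\end{abstract}

\tableofcontents

\section{Introduction and Main Results}

A superfluid responds to the rotation of its container by creating quantized vortices. If the walls are steep enough to withstand the centrifugal force, the rotation can be increased without limit. The ground state is then expected \cite{FB,FJS} to pass through the following phases:
\begin{itemize}
\item above a first critical speed, vortices appear and form a lattice;
\item above a second one, a hole opens at the center and the lattice occupies an annulus;
\item above a third one, the annulus is free of vortices and carries the circulation of a giant vortex.
\end{itemize}
Numerical and variational studies \cite{FJS,KF} find one more state between the last two, in which the vortices form a single regular ring. In this paper we describe how the lattice turns into the giant vortex, prove that the ring phase exists, and find the speed at which it sets in.

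Our model is the Gross-Pitaevskii (GP) functional on the unit disc $\mathcal B$,
\begin{equation}
\mathcal E^{\rm GP}[\Psi]=\int_{\mathcal B}|(\nabla-i\Omega r\vec e_\vartheta)\Psi|^2-\Omega^2r^2|\Psi|^2+\eps^{-2}|\Psi|^4 ,
\end{equation}
for $\Psi\in H^1_0(\mathcal B)$ with $\|\Psi\|_2=1$. Its minimum is $\gpe$. We write $\hat E$ and $g>0$ for the minimum and the radial minimizer of the same functional without the vector potential $\Omega r\vec e_\vartheta$. We set
\begin{equation}
\Omega_*=\frac{2}{3\pi\eps^2|\log\eps|},\qquad \kappa=\frac{\Omega_*}{\Omega},\qquad \La=\tfrac12|\log\eps| .
\end{equation}

Correggi, Pinsker, Rougerie and Yngvason \cite{CPRY} proved that the vorticity is uniform for $|\log\eps|\ll\Omega\ll\Omega_*$, and that the bulk contains no vortices for fixed $\kappa<1$. They left the intermediate regime open. The corresponding results for Neumann conditions are in \cite{CY,CRY}. The closest earlier work is that of Rougerie \cite{R}, also for Neumann conditions. He showed that, for $\log|\log\eps|/|\log\eps|\ll\kappa-1\ll1$, the vorticity seen on the scale of the annulus is close to the uniform measure on a circle. This does not distinguish one ring from many, and it says nothing about the spacing of the vortices. For fixed $\kappa>1$ the vortex distribution is left open in \cite{R}; the expected picture is discussed in \cite{CR}.

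Our results can be summarized as follows. For fixed $\kappa>1$ the vortices occupy an explicit band, which narrows as $\kappa$ decreases. The band becomes a single crystalline ring exactly at
\begin{equation}\label{ringspeed}
\Omega_{\rm ring}=\frac{2}{3\pi\eps^2|\log\eps|}\left(1-\frac{3+o(1)}{\sqrt{|\log\eps|}}\right).
\end{equation}

To state this precisely we use coordinates adapted to the annulus. For $\Omega\propto\Omega_*$ the density $g^2$ is close to the Thomas-Fermi (TF) density
\[
\tfm(r)=\tfrac12\eps^2\Omega^2(r^2-\Rh^2)_+,\qquad \Rh^2=1-\frac{2}{\sqrt\pi\eps\Omega},
\]
whose maximum is $\rho_0=\eps\Omega/\sqrt\pi$. We put
\begin{equation}
w=-\log\Rh,\qquad L=2\pi/w,\qquad x=-\vartheta/w\in\R/L\Z,\qquad y=1+w^{-1}\log r .
\end{equation}
The coordinate $z=x+iy$ is conformal and preserves orientation, and the TF annulus is $0\le y\le1$. All but $o(1)$ of the TF mass lies in
\[
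\At=\{|\log\eps|^{-1/2}\le y\le1-|\log\eps|^{-1}\}.
\]

A \emph{vortex family} for a minimizer $\Psi$ is a finite set of disjoint closed discs in the $z$ coordinate with two properties. Their radii are at most $|\log\eps|^{-50}$ and $\Psi\neq0$ on their boundaries. Outside them $|\Psi|\ge g/2$ in $\At$, except over a set of angles of measure $o(1)$. The \emph{vortices} are the discs centered in $\At$ around which $\Psi$ has a degree $d_i\neq0$. Their centers are denoted by $a_i=x_i+iy_i$, or by $(r_i,\vartheta_i)$.

\subsection{The Regime $\Omega\propto\Omega_*$: A Band of Vortices}

For $\kappa>1$ let $y_-=1/(2\sqrt\kappa)$, and let $y_+$ be the unique solution in $(y_-,1)$ of
\begin{equation}\label{yplus}
1+y^2=4\kappa y(1-y)^2(2+y).
\end{equation}

\begin{teo}[\textbf{Vortex band}]\label{band}
Let $\kappa>1$ be fixed. As $\eps\to0$,
\[
\gpe=\hat E+\frac{2}{9\pi\kappa^2\eps^2}\,(e(\kappa)+o(1)),
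\]
with $e(\kappa)$ given by \eqref{ekappa}. Every GP minimizer has a vortex family such that, for all smooth $f$ with compact support in $(\R/2\pi\Z)\times(0,1)$,
\begin{equation}\label{bandlaw}
\frac{\pi}{\Omega w}\sum_i d_i\,f(\vartheta_i,y_i)\longrightarrow\int_0^{2\pi}\!\!\int_{y_-}^{y_+}f(\vartheta,y)\left(1-\frac{y_-^2}{3y^2}\right)dy\,d\vartheta .
\end{equation}
The same limit holds with $|d_i|$ in place of $d_i$.
\end{teo}

\begin{rem}[Vortex density]
The number of vortices per unit area in the band is Feynman's value $\Omega/\pi$ times $1-y_-^2/(3y^2)$. As $\kappa\to\infty$ the band fills the annulus and we recover the uniform law of \cite{CPRY}. As $\kappa\to1$ it shrinks to the circle $y=1/2$. The underlying obstacle problem is of the type studied in \cite[Chapter 7]{SS1} and \cite{CR}.
\end{rem}

\subsection{The Regime $\kappa-1\propto|\log\eps|^{-1/2}$: Emergence of the Vortex Ring}

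We now assume, for a fixed $\tau>0$, that
\begin{equation}\label{window}
\Omega=\Omega_*\big(1-(\tau+o(1))|\log\eps|^{-1/2}\big).
\end{equation}
The width of the band is then comparable to the distance between vortices. Set
\[
N_\eps=\frac{8\tau}{9\sqrt\pi\,\eps\sqrt{|\log\eps|}},\qquad y_*=\frac{y_-+y_+}2,\qquad R_*=e^{-w(1-y_*)} .
\]

\begin{teo}[\textbf{The crystalline ring and its critical speed}]\label{ring}
Assume \eqref{window}. As $\eps\to0$, every GP minimizer has a vortex family with the following properties.
\begin{enumerate}
\item There are $N_\eps(1+o(1))$ vortices of degree one, and $\sum_{d_i\ne1}|d_i|=o(N_\eps)$.
\item Let $\tau<3$, and label the vortices by increasing angle. For all but $o(N_\eps)$ indices,
\[
r_i=R_*+o(N_\eps^{-1}),\qquad \vartheta_{i+1}-\vartheta_i=\frac{2\pi}{N_\eps}(1+o(1)).
\]
\item Let $\tau>3$. There is $c(\tau)>0$ such that, for small $\eps$ and every $R>0$, at least $c(\tau)N_\eps$ vortices satisfy $|r_i-R|\ge c(\tau)/N_\eps$.
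\end{enumerate}
Moreover, for $\tau\le3$,
\begin{equation}\label{ringenergy}
\gpe=\hat E+\rho_0L\La^2e(\kappa)+\pi\rho_0N_\eps\left(\frac{\gamma}{2\pi}+\frac12\log\frac{27}{64\sqrt\pi\,\tau^2}+\frac{2\tau^2}{27}+o(1)\right),
\end{equation}
where $\gamma$ is the vortex core constant \eqref{gamma}. For $\tau>3$, $\gpe$ is lower than this by an amount of order $\rho_0N_\eps$.
\end{teo}

\begin{rem}[Nature of the transition]
For $\tau>3$ the ring is beaten by a zigzag, that is, by two staggered rings. We do not prove that the zigzag is then the ground state. Note also that item 2 allows $o(N_\eps)$ exceptional vortices; it does not assert an exact discrete symmetry of the minimizer.
\end{rem}

\subsection{The Zigzag Threshold for Logarithmic Chains}

Near the ring the vortices behave like logarithmic charges with unit spacing in a channel potential $BY^2$, where
\begin{equation}\label{B}
B=\frac{9\pi^2}{2\tau^2}.
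\end{equation}
A straight chain is linearly stable exactly for $B\ge\pi^2/2$. Such zigzag instabilities are familiar from trapped ions \cite{FDCM}. The difficulty is to show that no other configuration wins before the instability occurs. The crystallization theorem of \cite{SS3} assumes that the charges lie on a line, while the recent solution of the planar problem \cite{OA} concerns configurations filling the plane. Neither covers a channel.

For $z_i=(x_i,y_i)\in\R\times\R^d$ let
\begin{equation}
\mathcal H(z_1,\dots,z_N)=-\sum_{i\ne j}\log|z_i-z_j|+\sum_i\big(x_i^2+B|y_i|^2\big).
\end{equation}

\begin{teo}[\textbf{Sharp threshold for collinear minimizers}]\label{chain}
Let $N\ge3$ and $d\ge1$. If $B\ge N-1$, the minimizer of $\mathcal H$ is unique up to labeling: $y_i=0$, and the $x_i$ are the zeros of the Hermite polynomial $H_N$. If $0<B<N-1$, no minimizer lies on the $x$-axis.
\end{teo}

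For distinct points $p_j=X_j+iY_j$, $j=1,\dots,n$, of the cylinder $\C/R\Z$ we define
\begin{equation}
W(p)=-\sum_{i\ne j}\log\Big|2\sin\frac{\pi(p_i-p_j)}R\Big|+n\log n .
\end{equation}
It is invariant under translations and under a common rescaling of $p$ and $R$. It vanishes for equally spaced points on a horizontal line.

\begin{cor}[\textbf{Periodic chains}]\label{periodic}
Let $R=n$ and $X_1\le\dots\le X_n\le X_{n+1}:=X_1+n$. Then, with a universal $c>0$,
\begin{align}
W(p)+\frac{\pi^2}2\sum_jY_j^2&\ge0,\label{sharp}\\
W(p)+28\sum_jY_j^2&\ge c\sum_j\min\{(X_{j+1}-X_j-1)^2,1\}.\label{gaps}
\end{align}
\end{cor}

The constant $\pi^2/2$ is optimal. Indeed, the zigzag $p=(ih,1-ih)$ with $R=2$ has
\begin{equation}\label{zigzag}
\tfrac12\Big(W(p)+B\sum_jY_j^2\Big)=Bh^2-\log\cosh\pi h ,
\end{equation}
which is negative for small $h\neq0$ if $B<\pi^2/2$. By \eqref{B}, the value $B=\pi^2/2$ corresponds to $\tau=3$.

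\begin{rem}[Anisotropic traps]
For $d=1$, $\mathcal H$ is, up to scaling, the energy that locates $N$ vortices in a slowly rotating anisotropic harmonic trap \cite{IM}. Theorem \ref{chain} gives the exact anisotropy at which its minimizers line up along the long axis. The minimizer among points on the axis is due to Stieltjes \cite[Section 6.7]{Sz}, and the spectrum of its Hessian to Calogero \cite{Ca}. The new statement is global minimality.
\end{rem}

\subsection{Organization of the Paper}

Section \ref{prelim} reduces the problem to a weighted Ginzburg-Landau energy on a cylinder and proves the upper bounds. Section \ref{secband} proves Theorem \ref{band}, using the vortex balls and Jacobian estimates of \cite{Sa,J,JS}. Section \ref{secring} proves Theorem \ref{ring}. There we borrow the energy splitting and the averaging over blow-up centers from \cite{SS2}, and the smearing of charges from \cite{RS}. Section \ref{secchain}, which is independent of the others, proves Theorem \ref{chain} and Corollary \ref{periodic}. The Appendix contains the mean-field computations.

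\section{Preliminary Estimates: Reduced Energy and Trial Functions}\label{prelim}

Throughout, $\kappa>1$ stays bounded, $\nabla^\perp=(\partial_y,-\partial_x)$, and $O(\La^{-\infty})$ means smaller than any power of $\La^{-1}$.

\subsection{The Density Profile and Energy Decoupling}

We use three estimates from \cite[Propositions 2.3--2.5]{CPRY}:
\begin{itemize}
\item $g^2\le(1+o(1))\rho_0$ everywhere;
\item $|g^2-\tfm|\le C\eps^{7/4}\Omega^{5/4}$ for $\Rh+C(\eps\Omega)^{-1}\La^{-2}\le r\le1-C\eps^{1/2}\Omega^{-1/2}\La^{3/2}$;
\item $g^2\le C\eps\Omega\exp(-c\eps^{-1/6})$ for $r\le\Rh-C\eps^{7/6}$.
\end{itemize}
Let $\rho(y)=g^2/\rho_0$. Then $\rho\le2$, $\rho=O(\eps^\infty)$ for $y\le-1$, and
\begin{equation}\label{rho}
\rho=y+O(\La^{-\infty})\ \text{ on }[\La^{-1},1-\La^{-2}],\qquad \int_{[-2,1]\setminus[\La^{-1},1-\La^{-2}]}\rho\,dy=O(\La^{-2}).
\end{equation}
The last bound follows because $g^2$ and $\tfm$ have the same mass.

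Write $\Psi=g\,e^{i\lfloor\Omega\Rh^2\rfloor\vartheta}u$. For normalized $\Psi$, the Lassoued-Mironescu decoupling (\cite{LM}, \cite[Section 3.1]{CPRY}) reads $\mathcal E^{\rm GP}[\Psi]=\hat E+\rho_0\G[u]$, where
\begin{equation}
\G[u]=\int_{\R/L\Z}\int_{-\infty}^1\rho\,|\nabla u-ib\,e_xu|^2+\delta^{-2}r^2\rho^2(1-|u|^2)^2\;dy\,dx .
\end{equation}
Here $b=-w(\Omega r^2-\lfloor\Omega\Rh^2\rfloor)$ and $\delta^{-2}=\rho_0w^2\eps^{-2}$. Since $w=(1+O(w))/(\sqrt\pi\eps\Omega)$, we have
\begin{equation}\label{params}
\Omega w^2=3\kappa\La(1+O(w)),\qquad \delta^{-2}=\frac{3\kappa\La}{\sqrt\pi\,\eps}(1+O(w)),\qquad \rho_0L\La^2=\frac{2(1+O(w))}{9\pi\kappa^2\eps^2}.
\end{equation}
Moreover $b=b_0+O(\La^{-\infty})$ on $[-2,1]$, with $b_0(y)=-6\kappa\La y$. We write $\G$ for the reduced energy of a GP minimizer and $\G_S$ for its part in a set $S$.

We also need two facts about the energy of a vortex core. On the unit disc let $F_\xi(v)=\int|\nabla v|^2+\xi^{-2}(1-|v|^2)^2$. By \cite{BBH} the limit
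\begin{equation}\label{gamma}
\gamma=\lim_{\xi\to0}\Big(\min_{v=z\text{ on }|z|=1}F_\xi(v)-2\pi\log\tfrac1\xi\Big)
\end{equation}
exists. By \cite[Theorem 5.3]{AP}, if $\curl(iv_\xi,\nabla v_\xi)\to2\pi\delta_0$ in the dual of $W^{1,\infty}_0$, then, with no boundary condition,
\begin{equation}\label{core}
\liminf_{\xi\to0}\big(F_\xi(v_\xi)-2\pi\log\tfrac1\xi\big)\ge\gamma .
\end{equation}

\subsection{The Mean-Field Current}

With $q=(y_+^2-y_-^2)/(2y_+)$, define the cost function
\begin{equation}\label{H}
H(y)=\begin{cases}4\kappa y(y-y_-)^2,&0\le y\le y_-,\\ 0,&y_-\le y\le y_+,\\ 4\kappa(y+q)(y-y_+)^2,&y_+\le y\le1.\end{cases}
\end{equation}
The associated stream function, current, vortex density and line density are
\[
\Phi=\frac\La2(H-y),\quad J=b_0+\frac{\Phi'}y,\quad m=\frac\La{2\pi}\Big(6\kappa-\frac1{2y^2}\Big)\mathbf 1_{[y_-,y_+]},\quad \lambda=\int_0^1m .
\]
We check in the Appendix that $\Phi\in C^{1,1}$, $|\Phi|\le C\La\min(y^2,1-y)$, $|\Phi'|\le C\La y$, and
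\begin{equation}\label{Hprop}
J'=-2\pi m,\qquad y\,\dist(y,[y_-,y_+])^2\le H(y)\le y .
\end{equation}
We define $e(\kappa)$ by
\begin{equation}\label{ekappa}
\La^2e(\kappa)=\int_0^1\Big(\frac{\Phi'^2}y+2\pi\La ym\Big)dy=-\int_0^1\Big(2b_0\Phi'+\frac{\Phi'^2}y\Big)dy .
\end{equation}
The second equality follows by integrating $J\Phi'$ by parts, since $\Phi=-\La y/2$ on the support of $m$.

In the regime \eqref{window} we use the microscopic coordinate $Z=X+iY=\lambda(z-iy_*)$. The Appendix shows that $\lambda\asymp\sqrt\La$, that $y_*\to1/2$, and that the rescaled circumference is $N_0:=\lambda L=N_\eps(1+o(1))$. It also shows that, with $B$ as in \eqref{B},
\begin{equation}\label{micro}
\frac m{\lambda^2}\to m_0(Y):=\frac B{2\pi}\mathbf 1_{|Y|\le\pi/B},\qquad \zeta_\eps(Y):=\frac{\La H}{y_*}\to\zeta(Y):=B\Big(|Y|-\frac\pi B\Big)_+^2 .
\end{equation}
The first convergence is bounded and in $L^1$; the second is locally uniform. Finally we set
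\begin{equation}\label{consts}
c_\eps=\frac\gamma{2\pi}+\log\frac{\sqrt{y_*}}{\lambda\delta}-\La,\qquad e_0=\frac{\pi^2}{3B}-\log2\pi .
\end{equation}
The sum $c_\eps+e_0$ converges to the constant in \eqref{ringenergy}.

\subsection{Periodic Configurations and Upper Bounds}

Let $\sigma_p^\eta$ be the uniform probability measure on the circle $|Z-p|=\eta$, and
\[
k_\eta(p)=\log_+\frac\eta{|p|}+\int\log_+\frac\eta{|Z|}\,d\sigma_p^\eta\ \ge0 .
\]
By Newton's theorem, $k_\eta(p)$ is the interaction $-\log|p|$ of two point charges minus that of their smeared versions. It vanishes for $|p|\ge2\eta$.

Let $U(Y)=\pi\int|Y-Y'|m_0(Y')dY'$. It is convex, and a direct computation gives
\begin{equation}\label{U}
2U+\zeta=BY^2+\frac{\pi^2}B,\qquad \int Um_0=\frac{2\pi^2}{3B}.
\end{equation}

\begin{lem}[\textbf{Energy of a periodic configuration}]\label{perlem}
Let $p_1,\dots,p_n\in\C/R\Z$ be distinct and $\eta<R/4$. Let $\psi$ solve $-\Delta\psi=2\pi(\sum_i\sigma^\eta_{p_i}-\frac nRm_0)$ on the cylinder, with $\nabla\psi\in L^2$. Then
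\[
\frac1{2\pi}\int|\nabla\psi|^2+\sum_{i\ne j}k_\eta(p_i-p_j)=W(p)+n\log\frac R{2\pi n\eta}+\frac{2n}R\sum_i\int U\,d\sigma^\eta_{p_i}-\frac{2\pi^2n^2}{3BR},
\]
where $k_\eta$ is evaluated at the nearest periodic image.
\end{lem}

\begin{proof}
The kernel $G(Z)=-\log|2\sin(\pi Z/R)|$ solves $-\Delta G=2\pi\delta_0$ on the cylinder, and $\int_0^RG\,dX=-\pi|Y|$. Hence the potential of $m_0$ is $-U$. The function $G+\log|Z|$ is harmonic for $|Z|<R$ and equals $\log(R/2\pi)$ at the origin. Now expand the energy of the neutral charge distribution.
\end{proof}

\begin{pro}[\textbf{Upper bounds}]\label{upper}
For fixed $\kappa>1$, $\G\le L\La^2(e(\kappa)+o(1))$. Under \eqref{window}, for every fixed configuration $p$ of $K$ distinct points in $\C/K\Z$,
\begin{equation}\label{upperring}
\frac{\G-L\La^2e(\kappa)}{2\pi y_*N_0}\le c_\eps+e_0+\frac1K\Big(W(p)+B\sum_jY_j^2\Big)+o(1).
\end{equation}
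\end{pro}

\begin{proof}
Let $T=L/\lfloor\lambda L/K\rfloor$, so that $K/T=\lambda+O(1/L)$. For points $z_k=x_k+iy_k$ specified below, put
\[
v=e^{i\alpha x}\prod_{k=1}^K\frac{\sin(\pi(z-z_k)/T)}{|\sin(\pi(z-z_k)/T)|},\qquad j=\nabla\arg v .
\]
The $x$-average of $j$ is $\bar J(y)e_x$, where $\bar J$ is a step function that drops by $2\pi/T$ at each $y_k$. The difference $j-\bar Je_x$ decays exponentially, on the scale $T$, away from the rows $y=y_k$. We choose $\alpha$ so that $v$ is $L$-periodic and $\bar J=J+O(1/L)$ above and below the band and the rows.

Let $r_0=\La^{-40}$. Around each singularity $a$ of $v$ we modify $v$ in the disc $D(a,r_0)$. In the outer half we interpolate the phase to that of a pure vortex. In the inner half we insert the rescaled minimizer from \eqref{gamma}. The disc then has energy
\[
y_a\big(2\pi\log(r_0\sqrt{y_a}/\delta)+\gamma+o(1)\big).
\]
We cut the function off in $-2\le y\le-1$, at a cost $O(\eps^\infty)$. By Cauchy-Schwarz each core removes a mass $O(r_0\delta\sqrt\La)$ in the $z$ coordinate. The normalization constant is therefore $1+O(\delta\La^{-38})$, and it changes the energy by $o(L)$. By \eqref{rho}, the layers outside $[\La^{-1},1-\La^{-2}]$ contribute $O(L)$.

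In the remaining region we expand the square of $j-b_0e_x=(j-Je_x)+y^{-1}\Phi'e_x$. Up to $O(L)$, the cross term is
\[
2L\int\Phi'(\bar J-J)=4\pi\sum_a\Phi(y_a)+2\pi\La L\int ym .
\]
Writing ``out'' for the strip $0<y<1$ without the discs, we obtain
\begin{multline}\label{trial}
\G\le L\La^2e(\kappa)+\int_{\rm out}y|j-Je_x|^2\\
+\sum_a\Big[2\pi\La H(y_a)+2\pi y_a\Big(\log\frac{r_0\sqrt{y_a}}\delta-\La\Big)+y_a\gamma+o(1)\Big]+O(L).
\end{multline}

For fixed $\kappa$, take $x_k=0$ and let $y_k$ be the $(k-\frac12)/K$ quantile of $m$. Then $H(y_k)=0$ and $|\bar J-J|\le C\La/K$. The oscillating part $j-\bar Je_x$ and the bracket in \eqref{trial} contribute $O(\log\La)$ per vortex. Hence
\[
\G\le L\La^2\big(e(\kappa)+CK^{-2}\big)+O_K(L\La\log\La),
\]
and we let $K\to\infty$.

Under \eqref{window}, take $z_k=iy_*+p_k/\lambda$. The integral in \eqref{trial} is $O(\log\La)$ per vortex and is concentrated on bounded $Y$. We may thus replace the weight $y$ by $y_*$, at a cost $o(1)$ per vortex. Up to a further $o(1)$, the integral per period is the Dirichlet energy in Lemma \ref{perlem} with $n=R=K$ and $\eta=\lambda r_0$. That lemma and \eqref{U} give \eqref{upperring}.
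\end{proof}

\section{The Regime $\Omega\propto\Omega_*$}\label{secband}

Sections \ref{balls} and \ref{split} apply to both regimes. They use only the bound $\G\le CL\La^2$.

\subsection{Vortex Ball Construction and Jacobian Estimate}\label{balls}

Cut $\R/L\Z$ into intervals of equal length $\ell\in[\La^2,2\La^2]$. By averaging, we can place the cuts so that the energy within distance $4$ of them is at most $CL$. Each interval $I$ defines a cell
\[
S=I\times[\La^{-1},1-\La^{-2}].
\]
We call $S$ \emph{good} if $\G_S\le\La^5$, and \emph{bad} otherwise. Let $S'\subset S$ be the rectangle where $2\La^{-1}\le y\le1-2\La^{-2}$ and the distance to the cuts is at least $1$. We fix the radii
\[
r_1=\La^{-51},\qquad r_0=\La^{-40},\qquad r_2=\La^{-29}.
\]

\begin{lem}[\textbf{Vortex balls}]\label{balllem}
In a good cell there are disjoint closed discs $D_i\subset S$, with centers $a_i$ and total radius at most $r_1$, such that $|u|\ge1-\La^{-3}$ on each $\partial D_i$ and on $S'\setminus\bigcup D_i$. With $d_i=\deg(u,\partial D_i)$,
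\begin{equation}\label{crude}
\int_{D_i}|\nabla u|^2\ge2\pi|d_i|(\La-65\log\La),\qquad \sum_i|d_i|\le C\La^5 .
\end{equation}
If $j=\nabla\arg u$ and $f$ is Lipschitz and supported in $S'$, then
\begin{equation}\label{jac}
\Big|\int_{S'\setminus\bigcup D_i}j\cdot\nabla^\perp f-2\pi\sum_id_if(a_i)\Big|\le C\La^6r_1\|\nabla f\|_\infty .
\end{equation}
\end{lem}

\begin{proof}
On $S$ we have $\rho\ge1/(2\La)$ and $|b|\le C\La$. Hence
\begin{equation}\label{apriori}
\int_S(1-|u|^2)^2\le C\La^7\delta^2,\qquad\int_S|\nabla u|^2\le C\La^6 .
\end{equation}
By the coarea formula and Sard's theorem, there is a regular level $s\in(1-\La^{-3},1-\La^{-3}/2)$ such that $\{|u|=s\}\cap S$ has length at most $C\La^{25/2}\delta$. Cover this set by disjoint discs of total radius at most $\La^{13}\delta$.

Any two points outside these discs, at distance at least $\La^{-3}$ from $\partial S$, can be joined in $S$ without meeting the discs. So $|u|-s$ has a constant sign at such points. By \eqref{apriori} the sign is positive.

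We now use ball growth \cite[Chapter 4]{SS1}. Disjoint discs of total radius $t$ can be covered by disjoint discs of any total radius $t'>t$, with the following property. In each final disc $D$, every $S^1$-valued map defined off the initial discs has Dirichlet energy at least $2\pi|\deg(\partial D)|\log(t'/t)$. We take $t'=r_1$, apply this to $u/|u|$, and keep the discs that meet $S'$. Since $\log(1/\delta)\ge\La$, we obtain \eqref{crude}.

For \eqref{jac}, let $\tilde u=u/\max(|u|,s)$. Then $\curl(i\tilde u,\nabla\tilde u)$ vanishes on $S'$ outside the discs, has integral $2\pi d_i$ over $D_i$, and is bounded by $C|\nabla u|^2$. Integrate it against $f$ and use \eqref{apriori}. The contribution of $(i\tilde u,\nabla\tilde u)\cdot\nabla^\perp f$ inside the discs is at most $Cr_1\La^3\|\nabla f\|_\infty$.
\end{proof}

The discs of all good cells form the family in Theorems \ref{band} and \ref{ring}. In the proofs we call any disc with $d_i\ne0$ a vortex, even if it lies outside $\At$.

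\subsection{Energy Splitting}\label{split}

In a good cell let $\chi$ be a product cut-off supported in $S'$. It equals $1$ where $3\La^{-1}\le y\le1-3\La^{-2}$ and the distance to the cuts is at least $2$. Its gradient is $O(\La)$, $O(\La^2)$ and $O(1)$ in the inner, outer and lateral transition layers respectively. The bounds on $\Phi$ give $|\nabla(\chi\Phi)|\le C\La y$. Therefore \eqref{ekappa} yields
\begin{equation}\label{cut}
-\int_S\Big(2b_0\,\partial_y(\chi\Phi)+\frac{|\nabla(\chi\Phi)|^2}y\Big)=\ell\La^2e(\kappa)+O(\La^2).
\end{equation}

For use in Section \ref{secring}, we allow some vortex discs $D_i$ to be enlarged to $D_i'=D(a_i,r_0)\subset S'$, provided the vortex discs remain disjoint. For the other discs we put $D_i'=D_i$. Define
\[
E=j-b_0e_x-y^{-1}\nabla^\perp(\chi\Phi)\quad\text{on }S'\setminus\textstyle\bigcup D_i',
\]
and $E=0$ elsewhere, including the bad cells. Where $\chi=1$ we have $E=j-Je_x$ outside the discs.

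The enlarged discs have total area at most $C\La^5r_0^2$. By \eqref{jac}, \eqref{apriori} and \eqref{Hprop}, for $f$ supported in $\{\chi=1\}$ in one good cell,
\begin{equation}\label{curlE}
\Big|\int E\cdot\nabla^\perp f-2\pi\sum_id_if(a_i)+2\pi\int fm\Big|\le C\La^6\Big(r_1\|\nabla f\|_\infty+r_0\sup_{\rm enlarged}|\nabla f|\Big).
\end{equation}

Outside the discs, $|\nabla u-ibe_xu|^2\ge(1-\La^{-3})^2|j-be_x|^2$. We replace $\rho$ by $y$ and $b$ by $b_0$, and use the identity
\[
y|j-b_0e_x|^2=y|E|^2+2(j-b_0e_x)\cdot\nabla^\perp(\chi\Phi)-y^{-1}|\nabla(\chi\Phi)|^2 .
\]
In each vortex disc we drop $b$ and freeze the coefficients at $a_i$. By \eqref{apriori} this costs $O(\La^7r_0)$ in total. With \eqref{jac} and \eqref{cut} we obtain, for each good cell,
\begin{multline}\label{splitting}
\G_S-\ell\La^2e(\kappa)\ge\int_Sy|E|^2+4\pi\sum_id_i(\chi\Phi)(a_i)\\
+\sum_{d_i\neq0}\int_{D_i'}\Big(y_i|\nabla u|^2+\frac{y_i^2}{\delta^2}(1-|u|^2)^2\Big)-C\La^2 .
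\end{multline}
In a bad cell the left side exceeds $\La^5/2$.

Put $h_i=H(y_i)$ if $d_i>0$, and $h_i=y_i$ if $d_i<0$. Since $-\La y/2\le\Phi\le0$,
\begin{equation}\label{cost}
2\pi\La y_i|d_i|+4\pi d_i(\chi\Phi)(a_i)\ge2\pi\La|d_i|h_i .
\end{equation}
We insert \eqref{crude}, with no disc enlarged, and sum over the cells. This gives
\begin{multline}\label{Xi}
\Xi:=\int y|E|^2+2\pi\La\sum_i|d_i|h_i+\tfrac12\La^5\,\#\{\text{bad cells}\}\\
\le\G-L\La^2e(\kappa)+C\log\La\sum_iy_i|d_i|+CL .
\end{multline}
By \eqref{crude} and the choice of the cuts, we also have
\begin{equation}\label{ends}
\sum_iy_i|d_i|\le CL\La,\qquad\sum_{\dist(a_i,{\rm cuts})\le3}y_i|d_i|\le CL/\La .
\end{equation}

Let $\tilde\chi(x)$ be a cut-off with bounded derivative. It vanishes on the bad cells and within distance $2$ of the cuts, and it equals $1$ on the good cells beyond distance $3$ from the cuts.

\subsection{Completion of the Proof}

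\begin{proof}[Proof of Theorem \ref{band}]
Proposition \ref{upper}, \eqref{Xi} and \eqref{ends} give $\G=L\La^2(e(\kappa)+o(1))$ and $\Xi=o(L\La^2)$. With \eqref{params}, this proves the energy asymptotics. The bad cells have total length $o(L)$, so the discs form a vortex family.

On the support of $f$, the negative vortices and those near the cuts have total degree $o(L\La)$ in absolute value. Apply \eqref{curlE} to $f\tilde\chi$ and sum over the cells. Cauchy-Schwarz gives
\[
\sum_id_if(a_i)=\int fm\,dx\,dy+O(\sqrt{L\Xi})+o(L\La).
\]
The error is $o(L\La)$. By \eqref{params}, $m=\pi^{-1}\Omega w^2(1-y_-^2/(3y^2))(1+o(1))$ on the band. This proves \eqref{bandlaw}.
\end{proof}

\section{The Vortex Ring Regime}\label{secring}

We assume \eqref{window}, so that $N_0\asymp L\sqrt\La$. Proposition \ref{upper} gives $\G-L\La^2e(\kappa)\le CN_0$.

\subsection{Counting the Vortices}

Let $\varphi(y)$ be a fixed cut-off, equal to $1$ for $|y-\frac12|\le\frac18$ and supported in $|y-\frac12|\le\frac14$. By \eqref{curlE},
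\begin{equation}\label{count}
\sum_id_i(\varphi\tilde\chi)(a_i)=\lambda\int\tilde\chi\,dx+O(\sqrt{L\Xi})+o(L).
\end{equation}
Negative vortices, and those with $|y_i-\frac12|>\frac18$, have $h_i\ge cy_i$. Hence
\[
\sum_i y_i|d_i|\le C\big(N_0+\sqrt{L\Xi}+\Xi/\La\big).
\]
Inserting this in \eqref{Xi} gives
\begin{equation}\label{Xibound}
\Xi\le CN_0\log\La .
\end{equation}
In particular the bad cells have total length $o(L)$, and the right side of \eqref{count} is $N_0(1+o(1))$.

Let $\I$ be the set of positive vortices with three properties: $|y_i-y_*|\le\La^{-1/4}/2$; the distance to the cuts exceeds $3$; and the distance to every negative vortex exceeds $1/\lambda$.

\begin{lem}[\textbf{Discarded vortices}]\label{discard}
We have
\[
\sum_{i\notin\I}y_i|d_i|+\sum_{i\notin\I,\ a_i\in\At}|d_i|\le CN_0\La^{-1/2}\log\La,\qquad\sum_{i\in\I}d_i=N_0(1+o(1)).
\]
\end{lem}

\begin{proof}
Consider first a vortex that is negative or has $|y_i-y_*|>\La^{-1/4}/2$. By \eqref{Hprop} it has $h_i\ge cy_i\La^{-1/2}$, and also $h_i\ge c\La^{-1/2}$ if it lies in $\At$. These vortices are therefore controlled by \eqref{Xibound}. Those near the cuts are controlled by \eqref{ends}.

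The other vortices outside $\I$ are positive and lie near a negative one. The negative vortices with $y_i\geq1/4$ have total degree $N_-\le C\Xi/\La$ in absolute value. The positive vortices in question thus lie in at most $CN_-$ squares $Q$ of a grid of side $1/\lambda$. Apply \eqref{curlE} to a cut-off equal to $1$ on $Q$ and supported in $2Q$. The positive degree in $Q$ is then at most $C(1+\|E\|_{L^2(2Q)})$ plus the absolute negative degree in $2Q$. Summing over $Q$ gives
\[
C\big(N_-+\sqrt{N_-\Xi}\big)\le CN_0\La^{-1/2}\log\La .
\]
The last assertion of the lemma now follows from \eqref{count}.
\end{proof}

\subsection{Reduction to Point Charges}

Let $\I_0\subset\I$ consist of the vortices with $d_i=1$ that have no other vortex within distance $r_2$. We enlarge exactly these discs.

For $i\in\I_0$ we claim that the integral over $D_i'$ in \eqref{splitting} is at least
\begin{equation}\label{sharpcore}
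y_i\big(2\pi\log(r_0\sqrt{y_i}/\delta)+\gamma-o(1)\big)=2\pi y_i\big(\La+\log(\lambda r_0)+c_\eps-o(1)\big),
\end{equation}
uniformly in $i$. We may assume that the integral is $O(\La)$. With $\tilde u$ as in Lemma \ref{balllem}, we then have
\[
\|(iu,\nabla u)-(i\tilde u,\nabla\tilde u)\|_{L^1(D_i')}\le C\big(\La^{-3}r_0+\|1-|u|^2\|_{L^2(D_i')}\big)\sqrt\La=o(r_0).
\]
All other discs meeting $D_i'$ have degree zero, and $\La^6r_1=o(r_0)$. After rescaling $D_i'$ to the unit disc, the vorticity of $u$ therefore converges to $2\pi\delta_0$ as required in \eqref{core}. This proves the claim.

We now pass to the coordinate $Z$, in which the vortices are at $p_i=X_i+iY_i$. We rescale $E$ as a gradient, which preserves $\int|E|^2$ and the form of \eqref{curlE}. Fix a small $\eta>0$, put $s_0=\lambda r_0$, and define
\[
f_i=\log_+\frac\eta{\max(|Z-p_i|,s_0)},\qquad f=\sum_{i\in\I}d_if_i,\qquad E_\eta=(E-\nabla^\perp f)\mathbf 1_{\mathcal Z},
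\]
where $\mathcal Z=\{|y-y_*|\le\La^{-1/4}\}$.

We have $-\Delta f_i=2\pi(\sigma_{p_i}^{s_0}-\sigma^\eta_{p_i})$. Since $f_i$ is the sum of a superharmonic function and an $\eta^{-1}$-Lipschitz function,
\[
\int f_i\,d\sigma^{s_0}_{p_j}\le f_i(p_j)+s_0/\eta .
\]
Moreover $|\nabla f|\le C\La^5/s_0$ everywhere, and $|\nabla f|\le C\La^5/(\lambda r_2)$ on the enlarged discs. The error in \eqref{curlE} for this $f$ is thus $O(1)$ per cell. Only positive vortices lie in the support of $f$. It follows that
\begin{align}
\frac1{2\pi}\int_{\mathcal Z}\big(|E|^2-|E_\eta|^2\big)&=\frac1\pi\int E\cdot\nabla^\perp f-\frac1{2\pi}\int|\nabla f|^2\notag\\
&\ge\sum_{i\in\I}d_i\big(\Gamma_i-C\eta^2\big)-o(N_0),\label{smear}
\end{align}
where
\[
\Gamma_i=\sum_jd_jf_i(p_j)+\sum_{j\in\I}d_j\int f_i\,d\sigma^\eta_{p_j}.
\]
All terms in $\Gamma_i$ are nonnegative. For $i\in\I_0$,
\[
\Gamma_i\ge\log(\eta/s_0)+\sum_{j\in\I_0\setminus\{i\}}k_\eta(p_i-p_j)-o(1).
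\]
For $i\in\I\setminus\I_0$, either $d_i\ge2$ or there is a positive vortex within distance $r_2$. In both cases
\[
\Gamma_i\ge\log\frac\eta{\lambda r_0}+\log\frac\eta{\lambda r_2}\ge68\log\La-C_\eta .
\]
This exceeds the loss $65\log\La$ in \eqref{crude}.

We sum \eqref{splitting} over the cells. We use \eqref{sharpcore} for $i\in\I_0$, and \eqref{crude} with \eqref{cost} for the other vortices. By Lemma \ref{discard}, the vortices outside $\I$ contribute at least $-o(N_0)$. In $\int_{\mathcal Z}y|E|^2$, and in the terms of size $O(\log\La)$ per vortex, we replace the weight by $y_*$. By \eqref{Xibound} this costs $O(\La^{-1/4}N_0\log\La)$. With \eqref{smear} we arrive at
\begin{multline}\label{reduced}
\frac{\G-L\La^2e(\kappa)}{2\pi y_*}\ge\frac1{2\pi}\int|E_\eta|^2+\sum_{i\in\I_0}\Big(\zeta_\eps(Y_i)+\sum_{j\in\I_0\setminus\{i\}}k_\eta(p_i-p_j)\Big)\\
+\log\La\sum_{i\in\I\setminus\I_0}d_i+N_0\big(c_\eps+\log\eta-C\eta^2-o(1)\big).
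\end{multline}
The left side is at most $CN_0$, and all terms on the right except the last are nonnegative. Hence
\begin{equation}\label{I0}
\sum_{i\in\I\setminus\I_0}d_i=o(N_0),\qquad\#\I_0=N_0(1+o(1)),\qquad\sum_{i\in\I_0}Y_i^2\le CN_0 .
\end{equation}

\subsection{Stationary Configurations}

Consider a random pair $(P,E)$ whose law is invariant under horizontal translations. Here $P$ is a locally finite point configuration, $E\in L^2_{\rm loc}(\R^2;\R^2)$, and
\begin{equation}\label{statcurl}
\curl E=2\pi\Big(\sum_{p\in P}\sigma_p^\eta-m_0\Big).
\end{equation}
With $\Sigma=[0,1)\times\R$, its energy per unit length is
\[
\mathfrak E=\EE\Big[\frac1{2\pi}\int_\Sigma|E|^2+\sum_{p\in P\cap\Sigma}\Big(\zeta(Y)+\sum_{p'\ne p}k_\eta(p-p')\Big)\Big]+\log\eta .
\]
Multiple points have infinite energy, because $k_\eta(0)=\infty$.

Suppose that $\mathfrak E<\infty$. Test \eqref{statcurl} with $\varphi_1(X)\varphi_2(Y/T)$, for fixed cut-offs $\varphi_1,\varphi_2$, and take expectations. The term containing $\varphi_1'$ vanishes by stationarity, and the one containing $\varphi_2'$ is $O(T^{-1/2})$. Therefore $\EE\,\#(P\cap\Sigma)=1$, and consequently $\EE\sum_{P\cap\Sigma}Y^2<\infty$.

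Order the points by $X$, breaking ties by $Y$, and let $\Delta(p)$ be the horizontal distance from $p$ to the next point. Define
\[
\mathrm{def}(p)=\min(Y^2,1)+\min\{(\Delta(p)-1)^2,1\},\qquad\mathfrak D=\EE\sum_{p\in P\cap\Sigma}\mathrm{def}(p).
\]

\begin{pro}[\textbf{Lower bound for stationary configurations}]\label{stat}
Let $\eta$ be small and $\mathfrak E<\infty$. If $B\ge\pi^2/2$, then
\[
\mathfrak E\ge e_0+c_B\mathfrak D-C\eta|\log\eta|,
\]
where $c_B\geq0$, and $c_B>0$ if $B>\pi^2/2$. For any $B>0$ the same bound holds with $c_B=0$ if $P$ lies almost surely on a fixed horizontal line. The constants depend only on $B$.
\end{pro}

\begin{proof}
We cut out a long block and compare it with a periodic configuration. In this proof $o(\cdot)$ refers to $R\to\infty$.

\emph{Step 1: choice of the block.} Pick $X_0\in(0,1)$ and $T\in(R,2R)$ uniformly and independently, and let
\[
Q=(X_0,X_0+R)\times(-T,T),\qquad\beta=R^{1/4}\|E\|_{L^{4/3}(\partial Q)}.
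\]
By Fubini's theorem, $E$ almost surely has a trace in $L^2(\partial Q)$ and Green's formula holds on $Q$.

The function $\epsilon(Y)=\EE\int_0^1|E(X,Y)|^2dX$ is integrable. Fix $M$, and split $\partial Q$ into the parts $|Y|<M$ and $|Y|\ge M$. For $R>M$, H\"older's inequality gives
\[
\EE\beta^2\le C\sqrt{RM}\int\epsilon+CR\int_{|Y|\ge M}\epsilon .
\]
As $M$ is arbitrary, $\EE\beta^2=o(R)$.

Let $p_1,\dots,p_n$ be the points of $P$ with $X_0<X<X_0+R$. Let $\mathcal F$ be the event that the following three conditions hold:
\begin{itemize}
\item no point is within distance $\eta$ of the lines $X=X_0$ and $X=X_0+R$;
\item all $|Y_i|\le R-1$;
\item $|n-R|\le\sqrt R$.
\end{itemize}
The first fails with probability at most $4\eta$, and the second with probability $O(1/R)$. When both hold, \eqref{statcurl} gives $2\pi|n-R|=|\oint_{\partial Q}E\cdot dl|\le C\beta$. Hence $\PP(\mathcal F^c)\le4\eta+o(1)$. Since $\EE n=R$, we also get $\EE[n\mathbf 1_{\mathcal F^c}]\le(4\eta+o(1))R$.

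\emph{Step 2: comparison with the periodic field.} On $\mathcal F$, view the $p_i$ as points of $\C/R\Z$. Take $\psi$ as in Lemma \ref{perlem}, normalized by $\int_Q\psi m_0=0$. It is Lipschitz, and Green's formula gives
\[
\|\nabla\psi\|_2^2=2\pi\sum_i\int\psi\,d\sigma^\eta_{p_i}=\int_QE\cdot\nabla^\perp\psi+\oint_{\partial Q}\psi\,E\cdot dl .
\]
The rectangle $Q$ has bounded aspect ratio. By the trace inequality, the mean of $\psi$ on any horizontal section differs from its mean on $Q$ by $O(\|\nabla\psi\|_2)$. The normalization and the embedding $H^1(Q)\subset L^4(\partial Q)$ then give
\[
\|\psi\|_{L^4(\partial Q)}\le CR^{1/4}\|\nabla\psi\|_2 .
\]
Thus $\|\nabla\psi\|_2\le\|E\|_{L^2(Q)}+C\beta$. On $\mathcal F$ there are no terms $k_\eta$ across the seam of the cylinder. Consequently
\begin{equation}\label{block}
R(\mathfrak E-\log\eta)+o(R)\ge\EE\Big[\mathbf 1_{\mathcal F}\Big(\frac{\|\nabla\psi\|_2^2}{2\pi}+\sum_{i\ne j}k_\eta(p_i-p_j)+\sum_i\zeta(Y_i)\Big)\Big].
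\end{equation}

\emph{Step 3: the periodic inequality.} We use Lemma \ref{perlem}, the convexity of $U$, \eqref{U} and $|n-R|\le\sqrt R$. The expression in round brackets in \eqref{block} is at least
\[
R(e_0-\log\eta)+W(p)+B\sum_iY_i^2-C_\eta R^{-1/2}\Big(R+\sum_iY_i^2\Big).
\]
The last term has expectation $o(R)$.

Let $B\ge\pi^2/2$. Rescale the points by $n/R$ and apply a convex combination of \eqref{sharp} and \eqref{gaps}. Up to an error of the same form, this gives
\[
W(p)+B\sum_iY_i^2\ge c_B\sum_i\mathrm{def}(p_i).
\]
If instead the points lie on a horizontal line, then $W(p)\ge0$ by \eqref{sharp} and translation invariance.

For small $\eta$ we have $e_0-\log\eta>0$. Since $\mathrm{def}\le2$, Step 1 yields
\[
\mathfrak E-\log\eta\ge(1-4\eta)(e_0-\log\eta)+c_B(\mathfrak D-8\eta).\qedhere
\]
\end{proof}

\subsection{Completion of the Proof}

\begin{proof}[Proof of Theorem \ref{ring}]
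Item 1 follows from Lemma \ref{discard} and \eqref{I0}. For the other statements it suffices to argue along subsequences.

Translate the pair $(\{p_i\}_{i\in\I_0},E_\eta)$ horizontally by a uniform element of $\R/N_0\Z$. By \eqref{reduced} and \eqref{I0}, the resulting laws are tight, in the vague topology for the points and in $H^{-1}_{\rm loc}$ for the field. We first extract a limit $P$ of the points, which does not depend on $\eta$. For each $\eta$ we then extract a joint limit $(P,E)$. It is stationary.

A fixed bounded window lies, with probability tending to one, inside $\mathcal Z$, in a good cell and away from the cuts, and contains no vortex outside $\I_0$. On this event, \eqref{curlE} and the formula for $\Delta f_i$ show that
\[
\curl E_\eta-2\pi\Big(\sum_{i\in\I_0}\sigma^\eta_{p_i}-m_0\Big)\to0
\]
in the sense of distributions in the window. So \eqref{statcurl} holds for the limit. By lower semicontinuity, \eqref{reduced} gives
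\begin{equation}\label{liminf}
\liminf_{\eps\to0}\Big(\frac{\G-L\La^2e(\kappa)}{2\pi y_*N_0}-c_\eps\Big)\ge\mathfrak E-C\eta^2 .
\end{equation}

Let $\tau\le3$, that is, $B\ge\pi^2/2$. The bound \eqref{upperring} with $K=1$ and $p_1=0$ shows that the limit superior of the same expression is at most $e_0$. Apply Proposition \ref{stat} and let $\eta\to0$. This gives \eqref{ringenergy} and $c_B\mathfrak D=0$.

If $\tau<3$, then $\mathfrak D=0$. Since $P$ has one point per unit length, it is almost surely a horizontal translate of $\Z$. By Lemma \ref{discard} and \eqref{I0}, a window $[-2,2]\times\R$ contains, with probability tending to one, no vortex of $\At$ outside $\I_0$. The probability that it contains a point of $\I_0$ with $|Y|>M$ is at most $C/M^2$.

Fix $\alpha>0$. Call a pair of consecutive vortices regular if both have $|Y|<\alpha$ and their horizontal distance is within $\alpha$ of $1$. By the above, the gaps of regular pairs cover a length $(1-o(1))N_0$. There are thus at least $(1-o(1))N_0/(1+\alpha)$ regular pairs. Since $\alpha$ is arbitrary and the microscopic unit of length is $w/\lambda=2\pi/N_0$, item 2 follows.

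Let $\tau>3$. By \eqref{upperring} and \eqref{zigzag}, the limit superior of the expression in \eqref{liminf} is strictly less than $e_0$. It is bounded below by \eqref{reduced}, which proves the claim on the energy.

Suppose that item 3 fails. Then along a subsequence all but $o(N_0)$ vortices lie within $o(1)$ of a line $Y=Y_\eps$. By \eqref{I0}, $Y_\eps$ is bounded, so we may assume that it converges. The limit $P$ then lies on a fixed horizontal line. Proposition \ref{stat} and \eqref{liminf}, with $\eta\to0$, give the lower bound $e_0$, a contradiction.
\end{proof}

\section{The Zigzag Threshold}\label{secchain}

The proof of Theorem \ref{chain} has two ingredients. First we add transverse dimensions. A minimizer must then be stable against displacements in an unused direction, a condition with no counterpart in the plane. Second, we use an exact identity for triples of points. It is modeled on Melnikov's relation between the Cauchy kernel and Menger curvature \cite{M}.

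\begin{proof}[Proof of Theorem \ref{chain}]
Minimizers exist and consist of distinct points. On the axis, the unique minimizer is given by the zeros of $H_N$ \cite[Section 6.7]{Sz}. For the first assertion it therefore suffices to show that $y=0$ at every minimizer when $d>N$. The minimum is then the same for all $d$, and a minimizer for a smaller $d$ is also one for $d>N$.

We write $x_{ij}=x_i-x_j$, and similarly for other quantities. We set
\[
\mu_{ij}=|z_{ij}|^{-2},\qquad c_{ij}=\mu_{ij}x_{ij},\qquad s_{ij}=\mu_{ij}|y_{ij}|^2 .
\]
Thus $c_{ij}x_{ij}=1-s_{ij}$ and $c_{ij}^2=\mu_{ij}(1-s_{ij})$.

\emph{Step 1: equilibrium and stability.} At a minimizer,
\begin{equation}\label{EL}
\sum_{j\ne i}c_{ij}=x_i,\qquad\sum_{j\ne i}\mu_{ij}y_{ij}=By_i .
\end{equation}
Since $d>N$, some transverse direction is orthogonal to all the $y_i$. The second variations in this direction and in the $x$ direction give, for all $v\in\R^N$,
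\begin{equation}\label{stab}
\sum_{i<j}\mu_{ij}v_{ij}^2\le B|v|^2,\qquad\sum_{i<j}(\mu_{ij}-2c_{ij}^2)v_{ij}^2\le|v|^2 .
\end{equation}

\emph{Step 2: an inequality for each pair.} Define
\[
T_{ijk}=\mu_{ij}\mu_{jk}\mu_{ki}\,|x_{ij}y_{jk}-x_{jk}y_{ij}|^2,\qquad K_{ij}=\sum_{k\ne i,j}T_{ijk}.
\]
The quantity $T_{ijk}$ is symmetric in its indices. We claim that
\begin{equation}\label{pair}
K_{ij}+s_{ij}-2\mu_{ij}s_{ij}>0\qquad\text{whenever }y_i\ne y_j .
\end{equation}
Fix such a pair, and abbreviate $z=(x,y)=z_{ij}$, $\mu=\mu_{ij}$ and $s=s_{ij}$. For $k\ne i,j$ put
\[
\zeta_k=(\xi_k,\eta_k)=z_k-\tfrac12(z_i+z_j),\qquad g_k=\mu_{ik}\mu_{jk}.
\]
Then $\mu_{ik}-\mu_{jk}=2g_k\,z\cdot\zeta_k$. Define
\[
t=2\mu+\frac12\sum_k(\mu_{ik}+\mu_{jk})=2\mu+\sum_kg_k\Big(|\zeta_k|^2+\frac{|z|^2}4\Big).
\]
The first inequality in \eqref{stab}, with $v=e_i-e_j$, says that $t\le B$. Subtracting the equations \eqref{EL} for $i$ and $j$ gives
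\[
2\sum_kg_k(z\cdot\zeta_k)\zeta_k=\big((t-1)x,\ (t-B)y\big).
\]
Introduce
\[
P_1=\sum_kg_k\xi_k^2,\qquad P_2=\sum_kg_k(\eta_k\cdot y)^2,\qquad M=\sum_kg_k\xi_k(\eta_k\cdot y).
\]
The first component of the last equation, and the scalar product of its second component with $y$, read
\begin{equation}\label{PM}
2xP_1+2M=(t-1)x,\qquad2xM+2P_2=(t-B)|y|^2 .
\end{equation}
The second of these gives $-2xM\ge(B-t)|y|^2\ge0$.

We next show that $2P_1\ge t-1$. If $x\ne0$, multiply the first equation in \eqref{PM} by $x$ and use $xM\le0$. If $x=0$, the second equation forces $P_2=0$. Then $\mu_{ik}=\mu_{jk}$ and $c_{ik}^2=c_{jk}^2=g_k\xi_k^2$ for all $k$. The second inequality in \eqref{stab}, with $v=e_i-e_j$, now gives $2t-4P_1\le2$, as desired.

Finally,
\[
K_{ij}=\mu\sum_kg_k|x\eta_k-\xi_ky|^2\ge\mu\big(P_1|y|^2-2xM\big)\ge s(P_1+B-t).
\]
Since $N\ge3$, the definition of $t$ gives $2\mu<t-P_1$. Hence
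\[
K_{ij}/s+1-2\mu>2P_1+B-2t+1\ge B-t\ge0,
\]
which is \eqref{pair}.

\emph{Step 3: an exact identity.} For any three distinct points,
\begin{equation}\label{triple}
c_{ij}c_{ik}+c_{ji}c_{jk}+c_{ki}c_{kj}=T_{ijk}.
\end{equation}
To see this, divide by $\mu_{ij}\mu_{jk}\mu_{ki}$. The terms containing only $x$ coordinates cancel, and the others form the square in $T_{ijk}$.

Let $v\in\R^N$ and $q_i^\pm=\sum_{j\ne i}c_{ij}(v_i\pm v_j)$. Multiply \eqref{triple} by
\[
v_{ij}^2+v_{jk}^2+v_{ki}^2=2(v_{ij}^2+v_{ik}^2-v_{ij}v_{ik}),
\]
and sum over unordered triples. Using $\sum_kc_{ik}=x_i$, we get
\begin{align*}
\sum_{i<j}K_{ij}v_{ij}^2&=\sum_i\Big(2x_i\sum_{j\ne i}c_{ij}v_{ij}^2-(q_i^-)^2-\sum_{j\ne i}c_{ij}^2v_{ij}^2\Big)\\
&=2\sum_{i<j}(1-s_{ij})v_{ij}^2-|q^-|^2-2\sum_{i<j}c_{ij}^2v_{ij}^2 .
\end{align*}
Also
\[
|q^+|^2-|q^-|^2=4\sum_{i\ne j}x_iv_ic_{ij}v_j=4\sum_{i<j}(1-s_{ij})v_iv_j .
\]
Together these give
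\begin{equation}\label{identity}
\sum_{i<j}\big(2\mu_{ij}(1-s_{ij})+K_{ij}\big)v_{ij}^2+|q^+|^2=2\sum_{i<j}(1-s_{ij})(v_i^2+v_j^2).
\end{equation}

\emph{Step 4: conclusion.} The right side of \eqref{identity} is at most $2(N-1)|v|^2-\sum_{i<j}s_{ij}v_{ij}^2$. Take for $v$ each component of $y$ in turn, and sum. By \eqref{EL}, $\sum_{i<j}\mu_{ij}|y_{ij}|^2=B\sum_i|y_i|^2$. Therefore
\[
2(B-N+1)\sum_i|y_i|^2+\sum_{i<j}\big(K_{ij}+s_{ij}-2\mu_{ij}s_{ij}\big)|y_{ij}|^2\le0 .
\]
If $B\ge N-1$, then \eqref{pair} forces all the $y_i$ to be equal. By \eqref{EL} they vanish.

For the second assertion, consider the Hermite zeros and take $v_i=1/H_N'(x_i)$. In the expansion $1/H_N(x)=\sum_jv_j/(x-x_j)$, compare the regular parts at $x_i$. This gives
\[
\sum_{j\ne i}\frac{v_j}{x_{ij}}=-v_i\sum_{j\ne i}\frac1{x_{ij}},
\]
that is, $q^+=0$. The identity \eqref{identity} uses only \eqref{EL}, and it now reads $\sum_{i<j}\mu_{ij}v_{ij}^2=(N-1)|v|^2$. So the configuration is unstable in a transverse direction when $B<N-1$.
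\end{proof}

\begin{proof}[Proof of Corollary \ref{periodic}]
Apply Theorem \ref{chain} with $d=1$, $N=2k+1$ and $B=2k$, in the variable $Z$ defined by $x+iy=\pi Z/(2\sqrt k)$. The potential becomes
\[
\frac{\pi^2}{4k}X^2+\frac{\pi^2}2Y^2 .
\]
A multiple of $H_{2k+1}(\pi Z/(2\sqrt k))$ converges to $\sin\pi Z$, locally uniformly in $\C$ \cite[Eq.\ 18.11.8]{DLMF}. In particular the rescaled zeros converge to the integers.

Replace the zeros with indices in a fixed finite set $F\subset\Z$ by distinct points $p_j=j+\xi_j\notin\Z\setminus F$. The energy does not decrease. The remaining zeros enter the energy difference only through the polynomial divided by its linear factors indexed by $F$. This quotient converges locally uniformly. Letting $k\to\infty$ and using Euler's product for the sine, we obtain
\begin{equation}\label{finite}
\sum_{i<j}\omega\Big(\frac{\xi_j-\xi_i}{j-i}\Big)+\frac{\pi^2}2\sum_jY_j^2\ge0,\qquad\omega(\theta):=2\operatorname{Re}\theta-\log|1+\theta|^2,
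\end{equation}
where $\xi_j=0$ for $j\notin F$. We have added the linear term $2\operatorname{Re}\theta$, whose symmetric partial sums tend to zero. With it the series converges absolutely.

Now extend a configuration of $\C/n\Z$ by $p_{j+n}=p_j+n$, so that $\xi_j$ is periodic. After a small horizontal translation, no $p_j$ is an integer. Euler's product and the formula $\prod_{j=1}^{n-1}2\sin(\pi j/n)=n$ give
\begin{equation}\label{Wseries}
W(p)=\sum_{i=1}^n\sum_{l\ge1}\omega\Big(\frac{\xi_{i+l}-\xi_i}l\Big),
\end{equation}
because the linear terms cancel over a period. Apply \eqref{finite} to $M$ consecutive periods. The terms are $O(|i-j|^{-2})$, so the left side equals
\[
M\Big(W(p)+\frac{\pi^2}2\sum_{j=1}^nY_j^2\Big)+O(\log M).
\]
Letting $M\to\infty$ proves \eqref{sharp}.

For \eqref{gaps}, the ordering ensures that each argument in \eqref{Wseries} has the form $\theta=a-1+ih$ with $a\ge0$. Minimizing over $h$ gives
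\[
\omega(\theta)+4h^2\ge\begin{cases}2(a-1-\log a),&a\ge\frac12,\\ \log4-1+2a-4a^2\ \ge\ \log4-1,&0\le a\le\frac12.\end{cases}
\]
In both cases this is at least $c\min\{(a-1)^2,1\}$. Moreover
\[
\sum_{i=1}^n\sum_{l\ge1}\frac{(Y_{i+l}-Y_i)^2}{l^2}\le\frac{2\pi^2}3\sum_iY_i^2\le7\sum_iY_i^2 .
\]
Summing, and keeping only the terms with $l=1$ on the right, proves \eqref{gaps}.
\end{proof}

\appendix
\section{The Mean-Field Problem}

\subsection{The Cost Function}

Consider $q$ as a function of $y_+\in[y_-,1]$; it satisfies $q\geq0$ and $0<dq/dy_+\le1$. Since $4\kappa y_-^2=1$, equation \eqref{yplus} is equivalent to
\[
4\kappa(1+q)(1-y_+)^2=1,
\]
that is, to $H(1)=1$. The left side is strictly decreasing in $y_+$. It equals $(2\sqrt\kappa-1)^2>1$ at $y_+=y_-$ and vanishes at $y_+=1$. So $y_+$ exists and is unique.

The function $H$ is $C^{1,1}$. Each cubic in \eqref{H} has leading coefficient $4\kappa$ and linear coefficient $1$. Hence $(\Phi'/y)'=6\kappa\La$ outside the band, while $\Phi'=-\La/2$ inside it. This gives $J'=-2\pi m$. It also gives the bounds on $\Phi$, because $\Phi(0)=\Phi'(0)=\Phi(1)=0$.

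The lower bound on $H$ in \eqref{Hprop} is immediate. On $[0,y_-]$ we have $H=y(1-y/y_-)^2\le y$. On $[y_+,1]$, $H$ is convex with $H(y_+)=0$ and $H(1)=1$, so again $H\le y$.

\subsection{The Ring Scaling}

As $\kappa\to1$, differentiating the equations for $y_\pm$ gives
\[
y_-=\tfrac12-\tfrac14(\kappa-1)+O((\kappa-1)^2),\qquad y_+=\tfrac12+\tfrac5{12}(\kappa-1)+O((\kappa-1)^2).
\]
On the band, $m=(2\La/\pi)(1+o(1))$. Under \eqref{window} we have $\kappa-1=(\tau+o(1))/\sqrt{2\La}$. Therefore
\[
\lambda=\frac{2\tau}{3\pi}\sqrt{2\La}\,(1+o(1)),\qquad\frac{4\La}{\lambda^2}\to\frac{9\pi^2}{2\tau^2}=B .
\]
Near the band, $H=(2+o(1))\dist(y,[y_-,y_+])^2$. This proves \eqref{micro}.

Since $w=\frac32\sqrt\pi\,\eps|\log\eps|(1+o(1))$, we get $\lambda L=N_\eps(1+o(1))$. Finally, \eqref{params} and \eqref{consts} give
\[
c_\eps\to\frac\gamma{2\pi}+\frac12\log\frac{27\pi^{3/2}}{16\tau^2},\qquad e_0=\frac{2\tau^2}{27}-\log2\pi .
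\]
The sum of these two numbers is the constant in \eqref{ringenergy}.

\begin{thebibliography}{CPRY}

\bibitem[AP]{AP} R. Alicandro, M. Ponsiglione, Ginzburg-Landau functionals and renormalized energy: a revised $\Gamma$-convergence approach, \emph{J. Funct. Anal.} \textbf{266} (2014), 4890--4907.

\bibitem[BBH]{BBH} F. Bethuel, H. Brezis, F. H\'elein, \emph{Ginzburg-Landau Vortices}, Birkh\"auser, 1994.

\bibitem[Ca]{Ca} F. Calogero, On the zeros of the classical polynomials, \emph{Lett. Nuovo Cimento} \textbf{19} (1977), 505--508.

\bibitem[CPRY]{CPRY} M. Correggi, F. Pinsker, N. Rougerie, J. Yngvason, Critical rotational speeds in the Gross-Pitaevskii theory on a disc with Dirichlet boundary conditions, \emph{J. Stat. Phys.} \textbf{143} (2011), 261--305; arXiv:1012.1157.

\bibitem[CR]{CR} M. Correggi, N. Rougerie, Inhomogeneous vortex patterns in rotating Bose-Einstein condensates, \emph{Commun. Math. Phys.} \textbf{321} (2013), 817--860.

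\bibitem[CRY]{CRY} M. Correggi, N. Rougerie, J. Yngvason, The transition to a giant vortex phase in a fast rotating Bose-Einstein condensate, \emph{Commun. Math. Phys.} \textbf{303} (2011), 451--508.

\bibitem[CY]{CY} M. Correggi, J. Yngvason, Energy and vorticity in fast rotating Bose-Einstein condensates, \emph{J. Phys. A} \textbf{41} (2008), 445002.

\bibitem[DLMF]{DLMF} \emph{NIST Digital Library of Mathematical Functions}, dlmf.nist.gov.

\bibitem[FB]{FB} U. R. Fischer, G. Baym, Vortex states of rapidly rotating dilute Bose-Einstein condensates, \emph{Phys. Rev. Lett.} \textbf{90} (2003), 140402.

\bibitem[FDCM]{FDCM} S. Fishman, G. De Chiara, T. Calarco, G. Morigi, Structural phase transitions in low-dimensional ion crystals, \emph{Phys. Rev. B} \textbf{77} (2008), 064111.

\bibitem[FJS]{FJS} A. L. Fetter, B. Jackson, S. Stringari, Rapid rotation of a Bose-Einstein condensate in a harmonic plus quartic trap, \emph{Phys. Rev. A} \textbf{71} (2005), 013605.

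\bibitem[IM]{IM} R. Ignat, V. Millot, Energy expansion and vortex location for a two-dimensional rotating Bose-Einstein condensate, \emph{Rev. Math. Phys.} \textbf{18} (2006), 119--162.

\bibitem[J]{J} R. L. Jerrard, Lower bounds for generalized Ginzburg-Landau functionals, \emph{SIAM J. Math. Anal.} \textbf{30} (1999), 721--746.

\bibitem[JS]{JS} R. L. Jerrard, H. M. Soner, The Jacobian and the Ginzburg-Landau energy, \emph{Calc. Var. PDE} \textbf{14} (2002), 151--191.

\bibitem[KF]{KF} J.-K. Kim, A. L. Fetter, Dynamics of rapidly rotating Bose-Einstein condensates in a harmonic plus quartic trap, arXiv:cond-mat/0505078.

\bibitem[LM]{LM} L. Lassoued, P. Mironescu, Ginzburg-Landau type energy with discontinuous constraint, \emph{J. Anal. Math.} \textbf{77} (1999), 1--26.

\bibitem[M]{M} M. S. Melnikov, Analytic capacity: discrete approach and curvature of measure, \emph{Sb. Math.} \textbf{186} (1995), 827--846.

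\bibitem[OA]{OA} OpenAI, Triangular minimality for planar Coulomb renormalized energy, preprint (2026), github.com/openai/math.

\bibitem[R]{R} N. Rougerie, Vortex rings in fast rotating Bose-Einstein condensates, \emph{Arch. Ration. Mech. Anal.} \textbf{203} (2012), 69--135.

\bibitem[RS]{RS} N. Rougerie, S. Serfaty, Higher-dimensional Coulomb gases and renormalized energy functionals, \emph{Comm. Pure Appl. Math.} \textbf{69} (2016), 519--605.

\bibitem[Sa]{Sa} E. Sandier, Lower bounds for the energy of unit vector fields and applications, \emph{J. Funct. Anal.} \textbf{152} (1998), 379--403.

\bibitem[SS1]{SS1} E. Sandier, S. Serfaty, \emph{Vortices in the Magnetic Ginzburg-Landau Model}, Birkh\"auser, 2007.

\bibitem[SS2]{SS2} E. Sandier, S. Serfaty, From the Ginzburg-Landau model to vortex lattice problems, \emph{Commun. Math. Phys.} \textbf{313} (2012), 635--743.

\bibitem[SS3]{SS3} E. Sandier, S. Serfaty, 1D log gases and the renormalized energy: crystallization at vanishing temperature, \emph{Probab. Theory Relat. Fields} \textbf{162} (2015), 795--846.

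\bibitem[Sz]{Sz} G. Szeg\H{o}, \emph{Orthogonal Polynomials}, 4th ed., American Mathematical Society, 1975.

\end{thebibliography}

\end{document}
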